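\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmL}{Theorem}
\renewcommand{\thethmL}{\Alph{thmL}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ib}{\mathbf 1}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Ostrowski skew-product and discrepancy]{Ostrowski skew-product and
Kronecker sequences: a stable limit law for the discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kesten proved in 1964 that the discrepancy of the first $N$ multiples of a
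random number $\al$ is asymptotic in measure to $(2/\pi^2)\log N\log\log N$.
We determine the fluctuations around this value. They have size $\log N$ and
follow a totally skewed stable law of index one. The two one-sided
discrepancies are asymptotically independent, so the star discrepancy behaves
like the maximum of two independent stable variables. For the proof, we write
the discrepancy as an almost additive cocycle over the Ostrowski map, and we
use a transfer operator on the fibres to show that the orbit of the line
$y=N\al$ decorrelates outside a sparse set of resonant times.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the discrepancy function of the Kronecker sequence,
\[ \Ec_N(\al,x)=\#\{1\le k\le N:\{k\al\}<x\}-Nx \qquad (0\le x\le 1), \]
where $\{\cdot\}$ denotes the fractional part. Its extreme values are the
one-sided discrepancies $D_N^\pm(\al)=\sup_x \pm\Ec_N(\al,x)$. The
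\emph{discrepancy}, which is the largest counting error over all intervals, and
the \emph{star discrepancy} are
\[ D_N=D_N^++D_N^-,\qquad D_N^*=\max(D_N^+,D_N^-). \]
We do not divide these quantities by $N$. We find their limit distributions
when $\al$ is random and $N$ tends to infinity.

\subsection{Metric theory of the discrepancy}

For a fixed $\al$, the size of $D_N(\al)$ is governed by the continued fraction
of $\al$ and by the digits of $N$ in the associated numeration system; see
Ostrowski \cite{Os}, S\'os \cite{Sos} and Schoissengeier \cite{Sch}. It is
bounded along the denominators of the convergents, and its almost sure upper
envelope was found by Khintchine (see \cite[\S3.1]{DF1}). In particular, there
is no almost sure asymptotic formula. Kesten \cite{Ke64} proved that there is
one in measure:
\begin{equation}\label{eq:kesten}
\frac{D_N(\al)}{\log N\log\log N}\longrightarrow\frac{2}{\pi^2}.
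\end{equation}

Limit laws are known for several quantities that involve no supremum over
intervals. Kesten \cite{Ke60,Ke62} obtained a Cauchy law for the counting error
in one randomly translated interval, and Dolgopyat--Fayad \cite{DF2} extended
it to random boxes in higher dimension. Dolgopyat--Sarig \cite{DS} obtained a
Cauchy law for sums of the sawtooth function when $\al$ and $N$ are both
random. Closest in form to our result are the theorems of Borda
\cite{Bo1,Bo2}. They give joint stable laws for the maximum and the minimum
\emph{over time} of the sawtooth sums, and of the counting error in a fixed
interval of rational length. The model for such stable laws is L\'evy's theorem
on sums of partial quotients; see Heinrich \cite{He}.

For the discrepancy itself, Dolgopyat and Fayad ask in \cite[\S3.2]{DF1}
whether $D_N/(\log N)^d$ converges in distribution for a random translation of
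the $d$-dimensional torus. When $d=1$, \eqref{eq:kesten} shows that a centering
is necessary. It leaves open whether the centered quantity has a limit law, and
to our knowledge \eqref{eq:kesten} was the best result available. We settle
this one-dimensional problem.

\subsection{Set up and main results}

Let $\Xi$ be the standard totally skewed stable variable of index one, defined by
\[ \Eb\, e^{it\Xi}=\exp\Big(-|t|-\frac{2i}{\pi}\,t\log|t|\Big), \]
and let $\Xi_+$, $\Xi_-$ be independent copies of $\Xi$.

\begin{thmL}\label{thmA}
There is an absolute constant $\kappa\in\Rb$ with the following property. Put
\[ A_N=\frac1{\pi^2}\log N\log\log N+\kappa\log N. \]
If $\al$ has any absolutely continuous law on $[0,1]$, then, as $N\to\infty$,
\[ \frac{2\pi}{\log N}\big(D_N^+-A_N,\;D_N^--A_N\big)\longrightarrow(\Xi_+,\Xi_-)
\quad\text{in distribution.} \]
\end{thmL}

Taking the sum and the maximum of the two coordinates gives the following laws.

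\begin{thmL}\label{thmB}
Under the same assumption, we have in distribution
\[ \frac{\pi}{\log N}\,(D_N-2A_N)\longrightarrow \Xi+\frac{2\log 2}{\pi},
\qquad
\frac{2\pi}{\log N}\,(D_N^*-A_N)\longrightarrow\max(\Xi_+,\Xi_-). \]
\end{thmL}

Our approach comes from Berth\'e--Lee \cite{BL}, who derive limit theorems for
Ostrowski digits from the dynamics of the skew-product
\[ S(\al,y)=(\{1/\al\},\{y/\al\}). \]
Following Mayer \cite{Ma}, they cut the square along its diagonal and let the
transfer operator act on pairs of functions. This removes the discontinuities
caused by the Markov condition on the digits. We use the same cut on each
fibre, where it reduces the transfer operator to a $2\times2$ matrix.

The link with the discrepancy is that $D_N^\pm(\al)$ can be read from the
$S$-orbit of the point $(\al,\{N\al\})$, followed for about
\begin{equation}\label{eq:L}
L=\frac{\log N}{\lambda}\ \text{ steps},\qquad
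\lambda=\frac{\pi^2}{12\log 2}.
\end{equation}
Two difficulties arise that are absent from \cite{BL}.

First, a supremum over intervals is not a Birkhoff sum. It agrees with one up
to an error $O(\log N)$. This is enough for \eqref{eq:kesten}, but the error is
as large as the fluctuations that we want to find. We show that the error is an
almost additive cocycle with bounded increments, and that it obeys a law of
large numbers.

Secondly, the initial point is spread over a line, so its law is singular. The
fibre digit at time $j$ is essentially determined by the partial quotients of
$\al$ up to time $(L+j)/2$, which creates long-range dependence. The next
theorem says that this dependence affects few tuples of times. Here $\mu$ is
the absolutely continuous invariant measure of $S$, recalled in \eqref{eq:ito}.

\begin{thmL}[Theorem \ref{thm:mix}]\label{thmC}
Fix $k,\ell\ge1$. For all but $O(L^{k-1/3})$ of the $k$-tuples of integers
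$j_1,\dots,j_k\in[0,L]$, and for all functions $f_1,\dots,f_k$ of the first
$\ell$ pairs of digits with $|f_i|\le1$,
\[ \int_0^1\prod_{i=1}^k f_i\big(S^{j_i}(\al,\{N\al\})\big)\,d\al
=\prod_{i=1}^k\int f_i\,d\mu+O\big(e^{-L^{1/4}}\big). \]
\end{thmL}

The underlying principle, that large partial quotients form a Poisson process
marked by independent phases, is familiar from \cite{Ke60,DF2,DS}. Theorem
\ref{thmC} also covers the small partial quotients and their fibre digits, as
is needed to locate the centering within $o(\log N)$.

\medskip

In \S\ref{sec:prep}, we collect the facts on the Ostrowski map that we use. In
\S\ref{sec:cocycle}, we express the discrepancy as a cocycle. Theorem
\ref{thmC} is proved in \S\ref{sec:mix}, and Theorems \ref{thmA} and
\ref{thmB} in \S\ref{sec:limit}. Two arithmetical proofs are postponed to
\S\ref{sec:app}.

\section{The Ostrowski map and its fibres}\label{sec:prep}

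\subsection{Digits and cells}

Let $\al\in(0,1)$ be irrational and let $y\in[0,1)$. We write
$S^j(\al,y)=(\al_j,y_j)$, and we define the pairs of digits by
\[ a_{j+1}=\lfloor 1/\al_j\rfloor,\qquad b_{j+1}=\lfloor y_j/\al_j\rfloor
\qquad(j\ge0). \]
For a second point $x\in[0,1)$ of the same fibre, the corresponding objects are
denoted by $x_j$ and $c_{j+1}$. Let $p_j/q_j$ be the convergents of $\al$, with
$p_0/q_0=0/1$. We recall the classical relations
\begin{equation}\label{eq:theta}
\theta_j:=\al_0\cdots\al_j=(-1)^j(q_j\al-p_j),\qquad
\frac1{2q_{j+1}}<\theta_j<\frac1{q_{j+1}},\qquad \al_j\al_{j+1}<\frac12 .
\end{equation}
Iterating $y_j=\al_j(b_{j+1}+y_{j+1})$ gives
\begin{equation}\label{eq:expansion}
y=\sum_{i=1}^n b_i\theta_{i-1}+\theta_{n-1}y_n .
\end{equation}

A \emph{cylinder of depth $n$} is an interval of numbers $\al$ with prescribed
$a_1,\dots,a_n$. Its length lies between $1/(2q_n^2)$ and $1/q_n^2$. For fixed
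$\al$, an \emph{$\al$-cell of depth $n$} is a non-empty set of points $y$ with
prescribed $b_1,\dots,b_n$. The word $b_1\cdots b_n$ is \emph{admissible} if
$0\le b_i\le a_i$ for all $i$, and if $b_{i+1}=0$ whenever $b_i=a_i$ and $i<n$.

\begin{lem}\label{lem:cells}
The $\al$-cells of depth $n\ge1$ are intervals, indexed by the admissible words
in lexicographic order.
\begin{enumerate}
\item The map $y\mapsto y_n$ sends a cell affinely onto $[0,1)$ if $b_n<a_n$,
and onto $[0,\al_n)$ if $b_n=a_n$. The length of the cell is $\theta_{n-1}$ or
$\theta_n$, respectively.
\item When $\al$ runs over a cylinder of depth $n$, the left endpoint of the
cell of a given word is $k\al+k'$, with fixed integers $k,k'$ and $|k|\le2q_n$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $y\mapsto\{y/\al\}$ has $a_1$ increasing branches onto $[0,1)$, the
first of which is defined on $[0,\al)$. They are followed by one branch onto
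$[0,\al_1)$. The first assertion and (1) follow by induction. Assertion (2)
follows from \eqref{eq:theta}, \eqref{eq:expansion} and
$\sum_{i\le n}a_iq_{i-1}=q_n+q_{n-1}-1$.
\end{proof}

Ito \cite{Ito} (see also \cite{BL}) showed that $S$ preserves the probability
measure $\mu$ with density
\begin{equation}\label{eq:ito}
\frac{\al+2+\ib_{\{y<\al\}}}{2\log2\,(1+\al)^2}.
\end{equation}
Its first marginal is the Gauss measure $d\gamma=d\al/((1+\al)\log2)$.

\subsection{Transfer operator on the fibres}

The map $y\mapsto\{y/\al\}$ acts on densities by
\[ \Lc_\al\phi(y)=\al\sum_{b\ge0}\phi\big(\al(b+y)\big)\,\ib_{\{\al(b+y)<1\}} . \]
We call a probability density on $[0,1)$ a \emph{two-step density over $\al$}
if it has the form $u+v\ib_{[0,\al)}$ with $u,v\ge0$. The uniform densities on
$[0,1)$ and on $[0,\al)$ are examples, and so is the conditional density of
$\mu$ over $\al$.

\begin{lem}\label{lem:fibre}
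The operator $\Lc_{\al_{r-1}}\cdots\Lc_{\al_0}$ sends two-step densities over
$\al$ to two-step densities over $\al_r$. Any two of these images differ by
$O(2^{-r})$ in $L^1$, with an absolute constant.
\end{lem}

\begin{proof}
We have $\Lc_\al 1=\al(a_1+\ib_{[0,\al_1)})$ and $\Lc_\al\ib_{[0,\al)}=\al$.
Thus $\Lc_\al$ acts by $(u,v)\mapsto\al(a_1u+v,u)$, and it sends the ratio
$w=v/u\in[0,\infty]$ to $1/(a_1+w)\in[0,1]$. After $r\ge2$ steps the ratio is
$[0;a_r,\dots,a_2,a_1+w]$. As $w$ varies, this number stays in the closure of
one cylinder of depth $r-1$, whose length is $O(2^{-r})$. Finally, the density
$(1+w\ib_{[0,\al_r)})/(1+w\al_r)$ is a uniformly Lipschitz function of
$w\in[0,1]$.
\end{proof}

\subsection{Classical estimates for the base}

From now on, $\Pb$ and $\Eb$ refer to the Lebesgue measure in $\al$, and
$\Fc_j$ is the $\sigma$-algebra generated by $a_1,\dots,a_j$. We use three
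standard facts.

\begin{enumerate}
\item[(G1)] Given $\Fc_j$, the density of $\al_j$ is at most $2$. Hence
$\Pb(a_{j+1}=a\mid\Fc_j)\le2/a^2$ and $\Pb(a_{j+1}>A\mid\Fc_j)\le2/A$.
\item[(G2)] Given $\Fc_j$, the law of $\al_{j+r}$ has density $1+O(\rho^r)$
with respect to $\gamma$, for an absolute $\rho<1$.
\item[(G3)] There are $t_0,B>0$ such that
$\Eb\,q_j^{\,t}\le B\exp(\lambda jt+Bjt^2)$ for all $j\ge1$ and $|t|\le t_0$.
\end{enumerate}
The first two are the Brod\'en--Borel--L\'evy formula and the
Gauss--Kuzmin--L\'evy theorem \cite[Chapters 1 and 2]{IK}. For the third, let
$\mathcal G_s\phi(x)=\sum_{a\ge1}(a+x)^{-2s}\phi(1/(a+x))$. For real $s$ near
$1$, this operator has a positive continuous eigenfunction on $[0,1]$. The
eigenvalue is analytic in $s$, with value $1$ and derivative $-2\lambda$ at
$s=1$; see \cite{FV}. Since
$\Eb\,\theta_{j-1}^{-t}=\int_0^1\mathcal G_{1-t/2}^{\,j}1\,dx$, (G3) follows
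from \eqref{eq:theta}.

\section{Discrepancy as an almost additive cocycle}\label{sec:cocycle}

All implied constants in this section are absolute. In particular, they do not
depend on the partial quotients.

\subsection{A reciprocity formula}

For $M\in\Zb$, put
\[ F(\al,M,x)=\sum_{k=0}^{M-1}\big(\ib_{\{\{k\al\}<x\}}-x\big), \]
where $\sum_{k=0}^{M-1}$ means $-\sum_{k=M}^{-1}$ if $M<0$. Then
$|F(\al,M,x)|\le|M|$ and $\Ec_N(\al,x)=F(\al,N,x)+O(1)$. For $x,y\in[0,1)$,
define
\begin{equation}\label{eq:g}
g(\al,y,x)=\min(b_1,c_1)-\frac{xy}{\al}+1-\ib_{\{y<x\}}\ib_{\{y_1<x_1\}},
\end{equation}
and
\[ G_n(\al,y,x)=\sum_{j=0}^{n-1}(-1)^jg(\al_j,y_j,x_j). \]
Since $\min(b_1,c_1)=\lfloor\min(x,y)/\al\rfloor$, we have
\begin{equation}\label{eq:bridge}
g(\al,y,x)=\frac{\min(x,y)-xy}{\al}+O(1).
\end{equation}

The next proposition is a dynamical form of the explicit formulas of
\cite{Os,Sos,Sch}. The lemma after it is a bounded distortion property. Both
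are proved in \S\ref{sec:app}.

\begin{prop}\label{prop:recip}
Let $M\in\Zb$, $y=\{M\al\}$ and $M_1=-\lfloor M\al\rfloor$. Then
$y_1=\{M_1\al_1\}$. For $x\in(0,1)$ outside $\Zb+\al\Zb$, the point $x_1$ lies
outside $\Zb+\al_1\Zb$, and
\[ F(\al,M,x)+F(\al_1,M_1,x_1)=g(\al,y,x). \]
\end{prop}

\begin{lem}\label{lem:dist}
If $(\al,y,x)$ and $(\tilde\al,\tilde y,\tilde x)$ have the same digits
$(a_i,b_i,c_i)$ for $1\le i\le n$, then
$G_n(\al,y,x)=G_n(\tilde\al,\tilde y,\tilde x)+O(1)$.
\end{lem}

\subsection{The supremum over intervals}

Admissibility of the word $c_1\cdots c_n$ depends only on $a_1,\dots,a_n$. By
Lemma \ref{lem:dist}, the quantity $\sup_x\pm G_n(\al,y,x)$ therefore varies by
$O(1)$ when $(\al,y)$ moves with its first $n$ pairs of digits held fixed. Let
$H_n^\pm$ be its supremum under this constraint. Thus $H_n^\pm$ is a function
of the first $n$ pairs of digits, and
\begin{equation}\label{eq:H}
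H_n^\pm(\al,y)=\sup_{0\le x<1}\pm G_n(\al,y,x)+O(1).
\end{equation}
We also set
\[ X(\al,y)=\frac{b_1(a_1-b_1)}{a_1}. \]

\begin{prop}\label{prop:H}
For all $m,n,N\ge1$, the following hold.
\begin{enumerate}
\item $H_1^+=X+O(1)$ and $H_1^-=O(1)$.
\item $H_{n+m}^\pm=H_n^\pm+H_m^{\pm(-1)^n}\circ S^n+O(1)$.
\item $D_N^\pm(\al)=H_n^\pm(\al,\{N\al\})+O(1+N/q_n)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The function $x\mapsto\min(x,y)-xy$ has minimum $0$ and maximum $y(1-y)$.
Moreover,
\[ \frac{y(1-y)}{\al}=\frac{(b_1+y_1)(a_1-b_1+\al_1-y_1)}{a_1+\al_1}=X+O(1). \]
We conclude by \eqref{eq:bridge} and \eqref{eq:H}.

(2) The upper bound follows from \eqref{eq:H} and the identity
\begin{equation}\label{eq:cocycle}
G_{n+m}(\al,y,x)=G_n(\al,y,x)+(-1)^nG_m(\al_n,y_n,x_n).
\end{equation}
For the lower bound, take any $x,\xi\in[0,1)$, and let $c_1\cdots c_n$ be the
digits of $x$. Replace the last digit by $\min(c_n,a_n-1)$. The new word is
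admissible, and by Lemma \ref{lem:cells} its cell contains a point $\tilde x$
with $\tilde x_n=\xi$. Lemma \ref{lem:dist} gives
$G_{n-1}(\al,y,\tilde x)=G_{n-1}(\al,y,x)+O(1)$. Since
$|\tilde x_{n-1}-x_{n-1}|\le2\al_{n-1}$, and since the numerator in
\eqref{eq:bridge} is $1$-Lipschitz in $x$, the last term of $G_n$ also changes
by $O(1)$. Hence, by \eqref{eq:cocycle},
\[ G_{n+m}(\al,y,\tilde x)=G_n(\al,y,x)+(-1)^nG_m(\al_n,y_n,\xi)+O(1). \]
It remains to optimise $x$ and $\xi$ separately.

(3) Put $y=\{N\al\}$, $M_0=N$ and
$M_{j+1}=-\lfloor M_j\al_j\rfloor$. By Proposition \ref{prop:recip}, we have
$y_j=\{M_j\al_j\}$ for all $j$, and
\[ F(\al,N,x)=G_n(\al,y,x)+(-1)^nF(\al_n,M_n,x_n)
\qquad(x\notin\Zb+\al\Zb). \]
As $M_{j+1}=-\al_jM_j+y_j$, \eqref{eq:theta} gives $|M_n|\le N/q_n+4$. The
restriction on $x$ changes the suprema by $O(1)$ only. For $F$, this is because
it is piecewise affine in $x$ with jumps of size one. For $G_n$, it follows
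from Lemma \ref{lem:dist}, since every cell has non-empty interior.
\end{proof}

We now separate the unbounded part of $H_n^\pm$ by writing
\begin{equation}\label{eq:split}
H_n^\pm=\Sigma_n^\pm+R_n^\pm,\qquad
\Sigma_n^\pm=\sum_{\substack{0\le j<n\\(-1)^j=\pm1}}X\circ S^j .
\end{equation}
The remainder $R_n^\pm$ is a function of the first $n$ pairs of digits.
Proposition \ref{prop:H} gives
\begin{equation}\label{eq:R}
R_{n+m}^\pm=R_n^\pm+R_m^{\pm(-1)^n}\circ S^n+O(1),\qquad R_n^\pm=O(n).
\end{equation}

\begin{lem}\label{lem:kappa}
There is $\kappa_0\in\Rb$ such that $\int R_\ell^\pm\,d\mu=\kappa_0\ell+O(1)$
for both signs and all even $\ell$.
\end{lem}

\begin{proof}
Put $r_\ell^\pm=\int R_\ell^\pm\,d\mu$. For even $\ell$, \eqref{eq:R} and the
invariance of $\mu$ give $r_{k\ell}^\pm=kr_\ell^\pm+O(k)$. Computing
$r^\pm_{\ell\ell'}$ in two ways, we get
$r_\ell^\pm/\ell-r_{\ell'}^\pm/\ell'=O(1/\ell+1/\ell')$ for even $\ell,\ell'$.
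So $r_\ell^\pm/\ell$ converges, with error $O(1/\ell)$. The two limits agree,
since splitting $\ell+2$ as $1+\ell+1$ gives $r_{\ell+2}^+=r_\ell^-+O(1)$.
\end{proof}

\section{Decorrelation along a steep line}\label{sec:mix}

Let $N$ be large. With $L$ as in \eqref{eq:L}, put
\[ Z_j=S^j(\al,\{N\al\}),\qquad \delta=\lceil L^{2/3}\rceil,\qquad
\eta=\exp(-L^{1/4}), \]
and let $J=\Zb\cap[2\delta,L-6\delta]$. To each $j\in J$ we attach the time
$j^*=\lfloor(L+j)/2\rfloor$ and the union of two disjoint windows
\[ W(j)=[j-\delta,j+\delta]\cup[j^*-\delta,j^*+\delta]\subset[\delta,L]. \]
Times $j_1,\dots,j_k\in J$ are called \emph{non-resonant} if the sets $W(j_i)$
are pairwise disjoint. Each $W(j)$ meets $W(j')$ for only $O(\delta)$ values of
$j'$. Hence, for fixed $k$, only $O(L^{k-1}\delta)$ tuples in $J^k$ are resonant.

A cylinder of depth $t\le2L$ is called \emph{regular} if
\begin{equation}\label{eq:regular}
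|\log q_i-\lambda i|\le\delta/10\qquad(1\le i\le t).
\end{equation}
Apply Markov's inequality to (G3), with an exponent equal to a small multiple
of $\pm\delta/L$. It shows that the irregular cylinders of depth $t$ have total
measure $O(Le^{-c\delta^2/L})$ for some $c>0$, which is $O(\eta)$. We will also
use that $\lambda>1$.

\subsection{A martingale with two jumps}

We reveal the partial quotients of $\al$ one at a time. The next lemma shows
that information about the digits of $Z_j$ arrives only during the two windows
of $W(j)$.

\begin{lem}\label{lem:jumps}
Fix $\ell$, and let $f$ be a function of the first $\ell$ pairs of digits with
$|f|\le1$. For $j\in J$, put
\[ Y=f(Z_j),\qquad \bar Y(\al)=\int_0^1f\big(S^j(\al,y)\big)\,dy. \]
Then, up to an error $O_\ell(\eta)$ in $L^1(\Pb)$,
\[ \Eb[Y\mid\Fc_t]=
\begin{cases}
\int f\,d\mu&\text{if }t\le j-\delta,\\
\bar Y&\text{if }j+\delta\le t\le j^*-\delta,\\
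Y&\text{if }t\ge j^*+\delta.
\end{cases} \]
\end{lem}

\begin{proof}
Put $s=j+\ell$. We may assume that $\ell+1\le\delta$. We treat the three ranges
in reverse order.

\smallskip
\emph{Late times.} It suffices to take $t=j^*+\delta$. Let $C$ be a regular
cylinder of depth $t$, and put $Q=e^{\lambda s+\delta/10}$. Then
$q_s\le Q<N/4$. Suppose that $Y$ is not constant on $C$. Then, somewhere in
$C$, the point $N\al$ meets modulo $1$ the left endpoint of an $\al$-cell of
depth $s$. By Lemma \ref{lem:cells}(2), $C$ contains a fraction with
denominator $N-k$, where $|k|\le2Q$. There are $O(NQ)$ such fractions in
$[0,1]$, and $2t\ge L+j+2\delta-2$. So the regular cylinders on which $Y$ is
not constant have total measure
\[ O\big(NQ\,e^{-2\lambda t+\delta/5}\big)
=O_\ell\big(e^{-2\lambda\delta+3\delta/10}\big)=O_\ell(\eta). \]

\smallskip
\emph{Intermediate times.} Let $j+\delta\le t\le j^*-\delta$, let $C$ be a
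regular cylinder of depth $t$, and fix any irrational $\beta\in C$. We claim that
\begin{equation}\label{eq:middle}
\Eb[Y\mid C]=\bar Y(\beta)+O_\ell(\eta).
\end{equation}
Since $\beta$ is arbitrary, this proves the second case.

Given $C$, the number $N\al$ is uniform on the interval $K=NC$. Since
$2t\le L+j-2\delta$,
\[ |K|\ge\tfrac12\exp(-\lambda j+2\lambda\delta-\delta/5). \]
The $\beta$-cells of depth $j-\delta$ have length at most
\[ 1/q_{j-\delta}\le\exp(-\lambda j+\lambda\delta+\delta/10)
=O\big(|K|e^{-\delta/2}\big). \]
Thus, up to $O(e^{-\delta/2})$ in total variation, the law of $\{N\al\}$ given
$C$ is a mixture of uniform laws on such cells. After $j-\delta$ steps along
the orbit of $\beta$, each of these uniform laws becomes a two-step density, by
Lemma \ref{lem:cells}(1). So does the uniform law on $[0,1)$, by Lemma
\ref{lem:fibre}. Applying that lemma to the next $\delta$ steps gives
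\begin{equation}\label{eq:frozen}
\Eb\big[f\big(S^j(\beta,\{N\al\})\big)\,\big|\,C\big]=\bar Y(\beta)+O(\eta).
\end{equation}

It remains to replace $\beta$ by $\al$ on the left. By Lemma
\ref{lem:cells}(2), the points $(\al,y)$ and $(\beta,y)$ have the same first
$s$ pairs of digits, unless $y$ lies within $2q_s|C|$ of an endpoint of a
$\beta$-cell of depth $s$. These endpoints are at least $1/(2q_{s+1})$ apart,
and $|K|\ge1/q_{s+1}$. Given $C$, the exceptional event for $y=\{N\al\}$
therefore has probability
\[ O\big(q_sq_{s+1}|C|\big)=O_\ell\big(e^{-2\lambda\delta+2\delta/5}\big). \]
Together with \eqref{eq:frozen}, this proves \eqref{eq:middle}.

\smallskip
\emph{Early times.} It suffices to take $t=j-\delta$. By the previous case and
the tower property, we may replace $Y$ by $\bar Y$. Put
$r=\lfloor\delta/2\rfloor$ and $\Phi(\al)=\int_0^1f(S^r(\al,y))\,dy$. Two
applications of Lemma \ref{lem:fibre} give
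\[ \bar Y=\Phi(\al_{j-r})+O(2^{-r}),\qquad
\int f\,d\mu=\int f\circ S^r\,d\mu=\int\Phi\,d\gamma+O(2^{-r}). \]
By (G2), we have
$\Eb[\Phi(\al_{j-r})\mid\Fc_{j-\delta}]=\int\Phi\,d\gamma+O(\rho^{\,r})$. This
proves the first case.
\end{proof}

\subsection{Asymptotic independence}

The following statement contains Theorem \ref{thmC}, since only $O(\delta)$
integers of $[0,L]$ lie outside $J$.

\begin{thm}\label{thm:mix}
Fix $k,\ell\ge1$. Let $j_1,\dots,j_k\in J$ be non-resonant, and let
$f_1,\dots,f_k$ be complex functions of the first $\ell$ pairs of digits with
$|f_i|\le1$. For every $C\in\Fc_\delta$,
\[ \Eb\Big[\ib_C\prod_{i=1}^kf_i(Z_{j_i})\Big]
=\Pb(C)\prod_{i=1}^k\int f_i\,d\mu+O_{k,\ell}(\eta). \]
\end{thm}

\begin{proof}
Put $Y_i(t)=\Eb[f_i(Z_{j_i})\mid\Fc_t]$ and
$\Pi(t)=\Eb[\ib_C\prod_iY_i(t)]$. By Lemma \ref{lem:jumps}, up to $O(\eta)$,
the left side equals $\Pi(\lceil L\rceil)$ and the main term equals
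$\Pi(\delta)$.

The endpoints of the $2k$ windows cut $[\delta,\lceil L\rceil]$ into at most
$4k+1$ intervals. Let $[t,t']$ be one of them. There is an index $i$ such that
$(t,t')$ is disjoint from $W(j_h)$ for all $h\ne i$. For these $h$, Lemma
\ref{lem:jumps} gives $\Eb|Y_h(t')-Y_h(t)|=O(\eta)$. Hence
\[ \Pi(t')=\Eb\Big[\ib_C\,Y_i(t')\prod_{h\ne i}Y_h(t)\Big]+O(\eta)
=\Pi(t)+O(\eta), \]
where the last step is obtained by conditioning on $\Fc_t$. Summing over the
intervals finishes the proof.
\end{proof}

\section{Stable limit law for the discrepancy}\label{sec:limit}

Put $n=\lceil L\rceil+\delta$. On a regular cylinder of depth $n$ we have
$q_n\ge N$. By Proposition \ref{prop:H}(3) and \eqref{eq:split}, outside a set
of measure $O(\eta)$,
\begin{equation}\label{eq:reduction}
D_N^\pm=\Sigma_n^\pm(Z_0)+R_n^\pm(Z_0)+O(1).
\end{equation}
We study the two terms separately.

\subsection{Law of large numbers for the remainder}

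\begin{prop}\label{prop:lln}
For both signs, $R_n^\pm(Z_0)/L\to\kappa_0$ in probability.
\end{prop}

\begin{proof}
Fix an even $\ell$. By \eqref{eq:R} and Lemma \ref{lem:kappa},
\[ R_n^\pm(Z_0)=\kappa_0L+\sum_{j\in J\cap\ell\Zb}f(Z_j)
+O(L/\ell)+O_\ell(\delta),\qquad f=R_\ell^\pm-\int R_\ell^\pm\,d\mu . \]
The function $f$ has mean zero, is $O(\ell)$, and depends on $\ell$ pairs of
digits. We apply Theorem \ref{thm:mix} to the non-resonant pairs of times and
bound the other pairs trivially. This shows that the sum over $j$ has second
moment $O_\ell(L\delta+L^2\eta)=o(L^2)$. Let $N\to\infty$, and then
$\ell\to\infty$.
\end{proof}

\subsection{The Birkhoff sums}

The function $X$ vanishes when $b_1\in\{0,a_1\}$. For $1\le b<a$, the set with
first pair of digits $(a,b)$ lies above the diagonal and has area
$\int_{1/(a+1)}^{1/a}\al\,d\al$. By \eqref{eq:ito},
\begin{equation}\label{eq:mass}
\mu(a_1=a,\ b_1=b)=\frac{1+O(1/a)}{a^3\log2}\qquad(1\le b<a).
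\end{equation}
Since $\sum_bb(a-b)/a=(a^2-1)/6$, there is a constant $\kappa_1$ such that
\begin{equation}\label{eq:mean}
\int X\,\ib_{\{a_1\le A\}}\,d\mu=\frac{\log A}{6\log2}+\kappa_1+o(1)
\qquad(A\to\infty).
\end{equation}

\begin{prop}\label{prop:stable}
Put $T_\pm=\Sigma_n^\pm(Z_0)/L-(\log L)/(12\log2)$. There is $\kappa_2\in\Rb$
such that, for every cylinder $C$ and all $t_+,t_-\in\Rb$,
\[ \Eb\big[\ib_C\,e^{i(t_+T_++t_-T_-)}\big]\longrightarrow
\Pb(C)\,e^{\Psi(t_+)+\Psi(t_-)}, \]
where
\[ \Psi(t)=\frac{\pi}{24\log2}\Big(-|t|-\frac{2i}{\pi}\,t\log|t|\Big)
+i\kappa_2t . \]
\end{prop}

\begin{proof}
Note that $0\le X(Z_j)\le a_{j+1}$. Only $O(\delta)$ times $j<n$ lie outside
$J$. By (G1), with probability $1-O(\delta/L)$ all the corresponding partial
quotients are at most $L$, and their sum on this event has expectation
$O(\delta\log L)$. So these times contribute $o(L)$ in probability, and we
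discard them.

Let $J_+$ and $J_-$ be the sets of even and odd elements of $J$, so that
$\#J_\pm=L/2+O(\delta)$. Fix $\ep\in(0,1)$. We split the terms into three
classes according to the size of $a_{j+1}$.

\smallskip
\emph{Large terms.} By (G1), the probability that $a_{j+1}>L/\ep$ for some
$j\in J$ is at most $2\ep$.

\smallskip
\emph{Small terms.} Put $X^\flat=X\ib_{\{a_1\le\ep L\}}$ and
$m=\int X^\flat\,d\mu=O(\log L)$. By (G1),
\[ \Eb\,X^\flat(Z_j)^2=O(\ep L),\qquad \Eb\,X^\flat(Z_j)=O(\log L),\qquad
\Eb\,X^\flat(Z_j)X^\flat(Z_{j'})=O(\log^2L) \]
for $j\ne j'$. We use these bounds for the diagonal terms and for the
$O(L\delta)$ other resonant pairs. For the non-resonant pairs, we apply Theorem
\ref{thm:mix} to $(X^\flat-m)/L$. We obtain
\[ \Eb\Big(\frac1L\sum_{j\in J_\pm}\big(X^\flat(Z_j)-m\big)\Big)^2
=O\Big(\ep+\frac{\delta\log^2L}{L}+L^2\eta\Big)=O(\ep)+o(1). \]
By \eqref{eq:mean}, the small terms and the centering together contribute to
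$T_\pm$ the constant
\begin{equation}\label{eq:drift}
\frac{\log\ep}{12\log2}+\frac{\kappa_1}{2},
\end{equation}
up to an error whose $L^2$ norm is $O(\sqrt\ep)+o(1)$.

\smallskip
\emph{Middle terms.} For $j\in J_\pm$, put
\[ \phi_j=\big(e^{it_\pm X/L}-1\big)\ib_{\{\ep L<a_1\le L/\ep\}} . \]
The factor of $e^{i(t_+T_++t_-T_-)}$ that comes from the middle terms is
$\prod_{j\in J}(1+\phi_j(Z_j))$. Expanding the products, we have
\begin{multline}\label{eq:expand}
\Eb\Big[\ib_C\prod_{j\in J}\big(1+\phi_j(Z_j)\big)\Big]
-\Pb(C)\prod_{j\in J}\Big(1+\int\phi_j\,d\mu\Big)\\
=\sum_{I\subset J}\Big(\Eb\Big[\ib_C\prod_{j\in I}\phi_j(Z_j)\Big]
-\Pb(C)\prod_{j\in I}\int\phi_j\,d\mu\Big).
\end{multline}
By (G1), and since $\gamma$ also has density at most $2$, a term with $\#I=k$
has modulus at most $2(4/(\ep L))^k$. These terms therefore sum to at most
$2(4/\ep)^k/k!$ in modulus, uniformly in $N$. For fixed $k$, the resonant sets
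$I$ contribute $O_{k,\ep}(\delta/L)$, and the others contribute $O_k(L^k\eta)$
by Theorem \ref{thm:mix}. By dominated convergence in $k$, \eqref{eq:expand}
tends to zero.

Next, \eqref{eq:mass} expresses $L\int\phi_j\,d\mu$ as a Riemann sum in the
variables $s=a/L$ and $u=b/a$. For $j\in J_\pm$, we get
\[ L\int\phi_j\,d\mu\longrightarrow\frac1{\log2}\int_0^1\!\!\int_\ep^{1/\ep}
\big(e^{it_\pm su(1-u)}-1\big)\frac{ds}{s^2}\,du . \]

\smallskip
\emph{Conclusion.} Since $\int_0^1u(1-u)\,du=1/6$, the constant
\eqref{eq:drift} supplies the compensating term in
\[ \Psi_\ep(t)=\frac{i\kappa_1t}{2}+\frac1{2\log2}\int_0^1\!\!\int_\ep^{1/\ep}
\Big(e^{itsu(1-u)}-1-itsu(1-u)\ib_{\{s\le1\}}\Big)\frac{ds}{s^2}\,du . \]
Combining the three classes, we find for fixed $t_\pm$ that
\[ \limsup_{N\to\infty}\Big|\Eb\big[\ib_C\,e^{i(t_+T_++t_-T_-)}\big]
-\Pb(C)\,e^{\Psi_\ep(t_+)+\Psi_\ep(t_-)}\Big|=O(\sqrt\ep). \]
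Finally, we use the classical formula
\[ \int_0^\infty\big(e^{i\tau s}-1-i\tau s\ib_{\{s\le1\}}\big)\frac{ds}{s^2}
=-\frac\pi2|\tau|-i\tau\log|\tau|+ic_0\tau, \]
in which $c_0$ is a real constant. Taking $\tau=tu(1-u)$ and integrating over
$u$ shows that $\Psi_\ep(t)\to\Psi(t)$ as $\ep\to0$, for a suitable real
$\kappa_2$.
\end{proof}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}

Linear combinations of indicators of cylinders are dense in $L^1[0,1]$. So
Proposition \ref{prop:stable} remains true when $\ib_C$ is replaced by any
probability density and $\Pb(C)$ by $1$. Convergence in probability is
preserved under an absolutely continuous change of law. Hence Proposition
\ref{prop:lln} also holds for such a density, and \eqref{eq:reduction} holds
with probability tending to one.

The function $e^{\Psi}$ is the characteristic function of
$\frac{\pi}{24\log2}\Xi$ plus a constant. By L\'evy's continuity theorem, there
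is therefore an absolute constant $\kappa_3$ such that
\[ \Big(\frac{D_N^\pm}{L}-\frac{\log L}{12\log2}-\kappa_3\Big)_\pm
\longrightarrow\frac{\pi}{24\log2}\,(\Xi_+,\Xi_-) \]
in distribution. By \eqref{eq:L}, we have
\[ \frac{\pi L}{24\log2}=\frac{\log N}{2\pi},\qquad
\frac{L\log L}{12\log2}=\frac{\log N}{\pi^2}\,(\log\log N-\log\lambda). \]
This proves Theorem \ref{thmA}, with
$\kappa=\kappa_3/\lambda-(\log\lambda)/\pi^2$.

Theorem \ref{thmB} follows from the continuous mapping theorem, because a
comparison of characteristic functions shows that $(\Xi_++\Xi_-)/2$ has the law
of $\Xi+(2\log2)/\pi$. \qed

\begin{rem}
The constant $\kappa$ involves the mean $\kappa_0$ of the remainder. Lemma
\ref{lem:kappa} determines $\kappa_0$ within $O(1/\ell)$ from words of length
$\ell$, but we have no closed form for it. We make no claim about the speed of
convergence in Theorem \ref{thmA}, or about the question of \cite[\S3.2]{DF1}
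in dimension $d\ge2$.
\end{rem}

\section{Appendix}\label{sec:app}

\subsection{Proof of Proposition \ref{prop:recip}}

Put $P=\lfloor M\al\rfloor=-M_1$, so that $M\al=P+y$. Then $y/\al=M-P/\al$,
which gives $y_1=\{-P\al_1\}=\{M_1\al_1\}$. The assertion on $x_1$ holds because
$\Zb+\al_1\Zb=\al^{-1}(\Zb+\al\Zb)$. In particular, $x_1>0$.

For $m\in\Zb$, the points of $\al\Zb$ in $[m,\infty)$ are
$m+\al(\{-m\al_1\}+i)$ with $i\ge0$. So, for $0\le z<1$,
\begin{equation}\label{eq:count}
\#\big(\al\Zb\cap[m,m+z)\big)=\lfloor z/\al\rfloor
+\ib_{\{\{-m\al_1\}<\{z/\al\}\}} .
\end{equation}
Now $F(\al,M,x)+Mx$ counts the points of $\al\Zb\cap(\Zb+[0,x))$ in $[0,M\al)$.
Here an interval $[0,u)$ with $u<0$ stands for $[u,0)$ counted negatively. We
split $[0,M\al)$ into $[0,P)$ and $[P,P+y)$.

Write $h(t)=\ib_{\{\{t\}<x_1\}}-x_1$ and $e_j=\ib_{\{y_j<x_j\}}$. By
\eqref{eq:count} with $z=x$, the first interval contributes
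\[ \frac{Px}{\al}+\sum_{m=0}^{P-1}h(-m\al_1)
=\frac{Px}{\al}-F(\al_1,-P,x_1)+h(0)-h(y_1), \]
for either sign of $P$. Moreover, $h(0)-h(y_1)=1-e_1$.

For the second interval, we use \eqref{eq:count} with $m=P$ and $z=\min(x,y)$.
The count is $b_1$ if $y<x$, and $c_1+e_1$ otherwise. In both cases it equals
$\min(b_1,c_1)+(1-e_0)e_1$.

Adding the two contributions and subtracting $Mx=(P+y)x/\al$, we obtain
\[ F(\al,M,x)=-F(\al_1,M_1,x_1)+\min(b_1,c_1)-\frac{xy}{\al}+1-e_0e_1 , \]
as required. \qed

\subsection{Proof of Lemma \ref{lem:dist}}

The terms $\min(b_{j+1},c_{j+1})+1$ in $G_n$ are the same for the two points.
We compare the two remaining kinds of terms in \eqref{eq:g}.

Put $\pi_j=\al_j\cdots\al_{n-1}$ and $\pi_n=1$. By \eqref{eq:theta}, we have
$\pi_j\le2^{-(n-j-1)/2}$. For $j<n$,
\begin{align*}
|\al_j-\tilde\al_j|&=\al_j\tilde\al_j\,|\al_{j+1}-\tilde\al_{j+1}|,\\
x_j-\tilde x_j&=\al_j(x_{j+1}-\tilde x_{j+1})
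+(\al_j-\tilde\al_j)\,\tilde x_j/\tilde\al_j .
\end{align*}
Downward induction gives first $|\al_j-\tilde\al_j|\le\tilde\al_j\pi_j$ for
$j<n$, and then $|x_j-\tilde x_j|\le(n-j+1)\pi_j$ for $j\le n$. The same bound
holds for $|y_j-\tilde y_j|$. Since $y_j/\al_j=b_{j+1}+y_{j+1}$, it follows that
\[ \Big|\frac{x_jy_j}{\al_j}-\frac{\tilde x_j\tilde y_j}{\tilde\al_j}\Big|
\le\frac{|x_j-\tilde x_j|}{\al_j}+|y_{j+1}-\tilde y_{j+1}|
\le2(n-j+1)\pi_{j+1}. \]
The sum of these bounds over $0\le j<n$ is $O(1)$.

It remains to treat $\sum_{j<n}(-1)^je_je_{j+1}$, where
$e_j=\ib_{\{y_j<x_j\}}$. If $b_{j+1}\ne c_{j+1}$, then $e_j$ is determined by
these two digits. Otherwise $e_j=e_{j+1}$. Let $j_0$ be the largest $i\le n$
with $b_i\ne c_i$, and let $j_0=0$ if there is none. For $j<j_0$, the value of
$e_j$ is determined by the common digits, so the terms with $j\le j_0-2$ agree
for the two points. For $j_0\le j\le n$ we have $e_j=e_n$, so the terms with
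$j\ge j_0$ alternate and their sum has modulus at most $1$. At most one term
remains, and it has modulus at most $1$. \qed

\end{document}
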